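# Concave flow with subpolynomial dependence on depth and accuracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mai, Peng, Rao and Vazirani compute a $(1-\epsilon)$-approximate maximum concave-weight flow in an acyclic network with $m$ arcs and depth $D$ in time $mD/\epsilon$, up to logarithmic factors. We replace $D/\epsilon$ by $(D/\epsilon)^\beta$ for every constant $\beta>0$, with polylogarithmic overhead. At high accuracy, the same algorithm solves exact minimum-cost flow on arbitrary directed graphs with polynomially bounded integer data in time $m\exp(O(\sqrt{\log m\log\log m}))$. This improves the previous bound of $m\exp(O(\log^{3/4}m\,\log\log m))$.

## 1. Introduction

A *network* is a directed multigraph $(V,E)$ with $m$ arcs, capacities $c_e>0$, and terminals $s,t$. A *flow* is a nonnegative combination of simple $s$–$t$ paths that respects the capacities.

In the *concave flow problem*, the network is acyclic and its longest $s$–$t$ path has $D$ arcs. Each arc has a concave function $\psi_e$ on $[0,c_e]$ with $\psi_e(0)\ge0$. Its derivative lies in $[w_{\min},w_{\max}]\subset(0,\infty)$ and can be queried in constant time. The goal is to maximize $\sum_e\psi_e(x_e)$ over flows $x$. Put $W=w_{\max}/w_{\min}$.

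Running times count arithmetic operations on reals, as in [MPRV17]. We do not track bit complexity.

### Previous results

Two incomparable kinds of bound are known.

* **Nearly linear in $m$, linear in $D/\epsilon$.** Mai, Peng, Rao and Vazirani [MPRV17] find a $(1-\epsilon)$-approximation in time $O(mD\epsilon^{-1}\log(2W)\log m)$. Even for bipartite matching, the best bounds that are nearly linear in $m$ carry a factor $1/\epsilon$ [DP14, ZH23].
* **Almost linear in $m$, at high accuracy.** Chen et al. [CKL+22] solve minimum-cost flow in time $m\exp(O(\log^{7/8}m\log\log m))$. They also solve convex-cost flow in $m^{1+o(1)}$ time, given suitable barriers for the costs. Van den Brand et al. [BCK+24] improve minimum-cost flow to $m\exp(O(\log^{3/4}m\log\log m))$.

To our knowledge, the last bound is the best known on general graphs. The recent algorithms of [LW26, KMPS26] do not improve it. For linear costs on dense graphs, $\tilde O(m+|V|^{1.5})$ time is also known [BLL+21].

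### New results

**Theorem 1.** Let $0<\epsilon<1$, $L=\log_2(4m/\epsilon)$ and $R=\min\{m,D/\epsilon\}$. A Las Vegas algorithm finds a $(1-\epsilon)$-approximate concave flow in expected time
$$m\,\log(2W)\cdot L^{O(1)}\exp\!\Big(O\big(\sqrt{\log R\,\log L}\big)\Big).$$

By the AM–GM inequality, for every fixed $\beta\in(0,1)$ this is
$$O\big(m\,(D/\epsilon)^{\beta}\,\log(2W)\,\log^{O(1/\beta)}m\big).$$

**Corollary 2.**

1. Minimum-cost flow, and hence maximum flow, on any directed graph with polynomially bounded integer data can be solved exactly in expected time $m\exp(O(\sqrt{\log m\log\log m}))$.
2. For every fixed $\beta>0$, a $(1-\epsilon)$-approximate maximum-weight bipartite $b$-matching with weight ratio $W$ can be found in expected time $m\,\epsilon^{-\beta}\log(2W)\log^{O(1)}m$.

Our algorithm is randomized and its polylogarithmic factors are large. The deterministic algorithm of [MPRV17] remains faster when $D/\epsilon$ is below a fixed power of $\log m$.

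### Method and credit

Following [BCK+24], we decrease a smoothed dual objective by shifting vertex potentials along cuts of a tree that approximates an auxiliary undirected graph. As in [Li26, LW26], the potentials determine a tentative flow.

The auxiliary capacities both rise and fall, so [BCK+24] needs a fully dynamic expander hierarchy. We use only the much simpler insertion-only hierarchy of [Gor19, §6.6] and [CGH+20], which retains outdated capacities. We rebuild it on a schedule modelled on the rebuilding game of [CKL+22].

There are two main new ingredients.

* **Averaging over stalls.** When the tree has no good cut, we obtain a flow that may be infeasible because it uses outdated capacities. We show that a geometrically weighted average of such flows, taken over consecutive rebuilds, is feasible.
* **Large batches.** Our barrier varies slowly at a scale $\delta\approx\epsilon/D$, whatever the capacities are. This lets us make about $\delta m$ moves at once. The hierarchy then has to shrink the graph only by a factor $1/\delta$, rather than by a factor $m$.

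Section 5 adapts the scaling scheme of [DP14, MPRV17]. Section 6 uses repeated piecewise-linear approximation, in the spirit of [HS90].

## 2. Tools and the core problem

Write $z^+=\max(z,0)$, $z^-=\max(-z,0)$, and $\nabla_e y=y_{\mathrm{head}(e)}-y_{\mathrm{tail}(e)}$. For $f\in\mathbb R^E$, let $\mathrm{ex}_f(v)$ be inflow minus outflow at $v$, and let $\nu(f)=\mathrm{ex}_f(t)$. In an undirected graph with arbitrarily oriented edges, $r$ *routes* a demand $g$ *with congestion* $\kappa$ if $\mathrm{ex}_r=g$ and $|r_e|\le\kappa\,\mathrm{cap}(e)$ for all $e$. We always discard zero-capacity arcs and isolated nonterminals.

Given a parameter $L\ge2$, call a positive number *moderate* if it lies in $[2^{-O(L)},2^{O(L)}]$. "With high probability" means with probability $1-2^{-CL}$, for any desired constant $C$. We write
$$\mathcal X(R)=L^{O(1)}\exp\big(O(\sqrt{\log R\log L})\big).$$
Multiplying $R$ by $L^{O(1)}$ does not change this bound.

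We use three published results. In Facts A and B, $G$ is a connected undirected graph with $m'$ edges, and $m'$ and all capacities are moderate. Both algorithms take time $m'L^{O(1)}$ and succeed with high probability. As usual, they are run with $L$ in place of the logarithm of the instance size.

**Fact A** [RST14, Pen16]. For some $Q=L^{O(1)}$, one can compute a rooted tree of height at most $Q$ whose leaves are the vertices of $G$, with the following property. Give each tree edge the capacity of the cut it defines in $G$. Then every demand on the leaves that can be routed in the tree with congestion $1$ can be routed in $G$ with congestion $Q$.

We suppress nodes with one child, so that all these cuts are nontrivial.

**Fact B** [She13, Pen16]. Any demand can be routed in $G$ with at most twice the optimal congestion.

**Fact C** [ST83, KP15]. In $O(m\log m)$ time, one can cancel cycles in a nonnegative arc vector until its support is acyclic. In the same time, one can round a fractional circulation under integer capacities to an integral one of no smaller linear weight.

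### The core problem

Take any network, possibly with cycles, with lengths $\ell_e\ge0$. A *potential* is a vector $y\in\mathbb R^V$ with $y_s=0$ and $y_t=1$. For $\sigma\ge0$ define
$$\mathrm{val}_\sigma(f)=\nu(f)-\sum_e(\ell_e+\sigma)f_e,\qquad F_\sigma(y)=\sum_e c_e(\nabla_e y-\ell_e-\sigma)^+ .$$
Let $P_\sigma$ be the maximum of $\mathrm{val}_\sigma$ over flows. For every $f\in\mathbb R^E$,
$$\sum_e(\nabla_e y-\ell_e-\sigma)f_e=\mathrm{val}_\sigma(f)+\sum_{v\ne s,t}y_v\,\mathrm{ex}_f(v).\tag{1}$$
Hence $P_\sigma\le F_\sigma(y)$. Clipping $y$ to $[0,1]^V$ does not increase $F_\sigma$.

**Theorem 3.** Let $0<\gamma\le1$ and $L=\log_2(4m/\gamma)$. For arbitrary capacities and nonnegative lengths, one can find a flow $f$ and a potential $y\in[0,1]^V$ with
$$F_\gamma(y)\le \mathrm{val}_0(f)$$
in expected time $m\,\mathcal X(\min\{m,1/\gamma\})$.

The main work is the following warm-started version.

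**Proposition 4.** Suppose that $\ell\in[0,1]^E$, that $m,\delta,\xi$ and all capacities are moderate, and that $5\delta\le\sigma\le1$. Let $y^0\in[0,1]^V$ be a given potential with $F_{\sigma-\delta}(y^0)\le P_\sigma+14\xi$. In time $m\,\mathcal X(\min\{m,1/\delta\})$ one can, with high probability, find a flow $f$ and a potential $y\in[0,1]^V$ with
$$F_\sigma(y)\le\mathrm{val}_{\sigma-5\delta}(f)+\xi .$$

## 3. Proof of Proposition 4

### 3.1 The barrier

For each nonterminal $v$, add *guard arcs* $(v,s)$ and $(t,v)$ of length $0$. From now on $m$ counts these too, which changes it by a constant factor. Put $\mu=\xi/(15m)$ and give the guard arcs capacity
$$c^*=F_{\sigma-\delta}(y^0)+10m\mu/\delta .$$
Guard arcs lie on no simple $s$–$t$ path, and they contribute nothing to $F$ on $[0,1]^V$. So they affect neither the hypothesis nor the conclusion.

Choose a positive integer $p=O(L)$ with $2^p\ge\max_e c_e/\mu$. For real $z$, define
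$$b_e=\max\Big\{\delta,\frac{2\mu}{c_e}\Big\},\qquad h_e(z)=b_e+|z|,\qquad u_e(z)=\max\Big\{\frac{\mu}{h_e(z)},\ \frac{c_e}{2}\Big(\frac{b_e}{h_e(z)}\Big)^p\Big\}.$$
Let $x_e(z)=u_e(z)$ for $z\le0$, and $x_e(z)=c_e-u_e(z)$ for $z\ge0$. Since $u_e(0)=c_e/2$, the function $x_e$ is continuous and increasing, and $u_e=\min\{x_e,c_e-x_e\}$. Also,
$$h_e(z)\ge\max\{\delta,\ \mu/u_e(z)\}.\tag{2}$$

**Lemma 5.**

(a) If $|z|\ge\delta$, then $|z|\,u_e(z)\le\mu$.

(b) If $0<\kappa\le1$ and $|z'-z|\le\kappa h_e(z)/(8p)$, then both $|x_e(z')-x_e(z)|$ and $|u_e(z')-u_e(z)|$ are at most $\kappa u_e(z)/2$.

*Proof.* We omit the subscript $e$.

(a) It suffices to show that $(c/2)(b/h)^p\le\mu/h$. If $b=2\mu/c$, this follows from $b/h\le1$. If $b=\delta$, then $b/h\le1/2$, so the left side is at most $c\delta2^{-p}/h\le\mu/h$.

(b) Between $z$ and $z'$ we have $h\ge(1-\frac1{8p})h(z)$, and therefore $u\le\frac87u(z)$. The derivative of $x$ there is at most $pu/h\le2p\,u(z)/h(z)$. Integrating gives the claim for $x$. The claim for $u=\min\{x,c-x\}$ follows. ∎

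For a potential $y$, put $z_e=\nabla_e y-\ell_e-\sigma$ and
$$\Phi(y)=\sum_e\phi_e(z_e),\qquad \phi_e(z)=c_ez^++\int_{|z|}^{10}u_e(\zeta)\,d\zeta .$$
Then $\phi_e'=x_e\in[0,c_e]$. Lemma 5(a) gives $\phi_e(-\delta)\le\mu\ln(10/\delta)$, so $\phi_e(z)\le c_e(z+\delta)^++\mu\ln(10/\delta)$ for all $z$. Thus
$$\Phi(y^0)\le c^*\qquad\text{and}\qquad\Phi(y^0)\le P_\sigma+O(m\mu L).\tag{3}$$
If $y\in[-3,4]^V$, then all $|z_e|\le10$, so
$$\Phi(y)\ge F_\sigma(y)\ge P_\sigma.\tag{4}$$

**Parameters.** Let $R=\min\{m,1/\delta\}$, and put
$$q=\lceil\delta m\rceil,\qquad d=1+\Big\lfloor\sqrt{\log R/\log L}\Big\rfloor,\qquad k=\big\lceil(m/q)^{1/d}\big\rceil .$$
Since $1\le m/q\le R$, we have
$$m\le qk^d\le2^dm,\qquad kL^{O(d)}\le\mathcal X(R)\le 2^{O(L)} .$$
Choose a positive integer $K=O(L)$ such that, for each $e$, any two values of $u_e$ on $[-10,10]$ have ratio at most $2^{K-1}$. Let $\Lambda$ be a sufficiently large constant multiple of $L$. Finally, put
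$$H=(d+1)Q,\qquad\kappa=2^{-d-5}Q^{-d-1},\qquad\rho=\min\Big\{(2K)^{-d},\ \frac{\kappa}{8p(\Lambda+4H)}\Big\}.$$
Both $1/\kappa$ and $1/\rho$ are $L^{O(d)}$.

### 3.2 The trees

Let $\bar G$ be the undirected graph obtained by identifying $s$ with $t$ and ignoring loops. Call its vertex set $\bar V$. The guard arcs make $\bar G$ connected.

To *shift* a set $A\subseteq\bar V$ by $\eta$, add $\eta$ to $y$ on $A$, and then subtract a constant from all of $y$ to restore $y_s=0$ and $y_t=1$. This changes $z_e$ by $\eta\nabla_e\mathbf 1_A$.

The algorithm starts at $y=y^0$. To *refresh* an arc $e$ is to store the current values
$$\bar z_e=z_e,\qquad\bar x_e=x_e(z_e),\qquad\bar u_e=u_e(z_e),\qquad\bar h_e=h_e(z_e).$$
All arcs are refreshed initially. Let $g=\mathrm{ex}_{\bar x}$, viewed as a demand on $\bar V$.

We keep a stack of rooted trees $T_0,\dots,T_i$ with $i\le d$. Each has $\bar V$ among its leaves. Let $u^{(j)}$ be the vector $\bar u$ at the moment the current $T_j$ was built.

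* To build $T_0=S_0$, apply Fact A to $G_0=\bar G$ with capacities $u^{(0)}$.
* To build $T_i$ for $i\ge1$, let $E_i$ be the set of arcs refreshed since $T_{i-1}$ was built.
  1. Let $A_i$ be the subtree of $T_{i-1}$ formed by its root and the paths from the root to all endpoints of $E_i$.
  2. Let $G_i$ consist of $A_i$, with its tree capacities, and the edges $E_i$, with capacities $u^{(i)}$.
  3. Apply Fact A to $G_i$. This gives a tree $S_i$ whose leaves are the nodes of $A_i$.
  4. Obtain $T_i$ from $T_{i-1}$ by deleting the edges of $A_i$ and adding $S_i$. Root it at the root of $S_i$.

If $E_i$ is empty, then $T_i=T_{i-1}$. Every $T_i$ has height at most $H$, and hence size $mL^{O(1)}$. The total capacity of $S_i$ is at most $2Q$ times that of $G_i$. Since $Q^{O(d)}=2^{O(L)}$, all capacities are moderate as long as every $|\bar z_e|\le10$.

For a tree edge $\tau$, let $V_\tau\subseteq\bar V$ be the set of vertices below it, and let $g(\tau)=\sum_{v\in V_\tau}g_v$. The set $V_\tau$ is the same in all trees of the stack that contain $\tau$. We say that $\tau$ *separates* $e$ if exactly one endpoint of $e$ lies in $V_\tau$.

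**Lemma 6.** A demand on $\bar V$ that can be routed in $T_i$ with congestion $1$ can be routed in $\bar G$, under capacities $\sum_{j\le i}u^{(j)}$, with congestion $Q^{i+1}$.

*Proof.* The case $i=0$ is Fact A. For $i\ge1$, the part of the routing inside $S_i$ routes a demand on the leaves of $S_i$. Replace it by a routing in $G_i$ with congestion $Q$. We now have a routing in $T_{i-1}\cup E_i$ with congestion $Q$. Its part in $T_{i-1}$ routes a demand supported on $\bar V$, and the induction hypothesis applies to that part. ∎

**Lemma 7.** Each edge $\tau$ of $T_i$ has a sampler that returns one random arc, such that every arc $e$ separated by $\tau$ is returned with probability at least $\max_{j\le i}u^{(j)}_e/\mathrm{cap}(\tau)$. In particular,
$$\sum_{e\text{ separated by }\tau}u_e^{(j)}\le\mathrm{cap}(\tau)\qquad\text{for all }j\le i.\tag{5}$$

*Proof.* For $\tau$ in $S_i$, pick an edge of $G_i$ crossing the cut of $\tau$, with probability proportional to its capacity. If it is an arc, return it. If it is an edge of $T_{i-1}$, call that edge's sampler. Edges outside $S_i$ keep their old samplers.

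The claim is immediate for $i=0$, so let $i\ge1$. Note that $u^{(i)}_e=u^{(i-1)}_e$ for $e\notin E_i$. An edge of $T_i$ outside $S_i$ has no node of $A_i$ below it. It therefore separates no arc of $E_i$, and the induction hypothesis applies.

Now suppose that $\tau\in S_i$ separates $e$. For each endpoint of $e$, take its lowest ancestor in $T_{i-1}$ that belongs to $A_i$, possibly the endpoint itself. These two nodes lie on opposite sides of the cut of $\tau$. So the path joining them in $A_i$ contains an edge $\tau'$ crossing that cut. This path is part of the $T_{i-1}$-path between the endpoints of $e$, so $\tau'$ separates $e$. For each $j<i$, the arc $e$ is therefore returned with probability at least
$$\frac{\mathrm{cap}(\tau')}{\mathrm{cap}(\tau)}\cdot\frac{u_e^{(j)}}{\mathrm{cap}(\tau')}.$$
This also covers $j=i$ unless $e\in E_i$. In that case $e$ itself crosses the cut in $G_i$, and it is picked with probability $u^{(i)}_e/\mathrm{cap}(\tau)$.

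Inequality (5) holds because the probabilities sum to at most $1$. ∎

Call an edge $\tau$ of the top tree *violated* if $|g(\tau)|>\kappa\,\mathrm{cap}(\tau)$.

**Lemma 8.** We can maintain the list of violated edges, and the sum of $|g(\tau)|$ over them, at the following costs.

* Building and later removing $T_0$ costs $mL^{O(1)}$.
* Building and later removing $T_i$, for $i\ge1$, costs $(1+N_i)L^{O(1)}$. Here $N_i$ is the number of refreshes between the builds of $T_{i-1}$ and $T_i$.
* Shifting a set $V_\tau$, drawing a sample, or refreshing an arc costs $L^{O(1)}$.

*Proof.* Store only the trees $S_j$, a record of the deleted edges, and a log of refreshes. The graph $G_i$ has size $O(1+N_iH)$ and is found by following parent pointers. For each edge of $S_i$, store the crossing edges of $G_i$ with prefix sums of their capacities. These lists have total size at most $2Q|E(G_i)|$, and a sample takes at most $d+1$ binary searches.

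Each edge $\tau$ of each $S_j$, deleted or not, stores $g(\tau)$ and an offset $o_\tau$. Up to an additive constant, $y$ is an explicit base vector plus $\sum_\tau o_\tau\mathbf 1_{V_\tau}$. A shift changes one offset.

The edges $\tau$ with $v\in V_\tau$ lie on the root paths of $v$ in the at most $d+1$ trees of the stack. So a refresh can read $z_e$, and update all affected values $g(\tau)$ and the list, in $L^{O(1)}$ time.

Consider building $T_i$. The total demand hanging from a node $a$ of $A_i$ equals $g$ of its parent edge (zero for the root), minus the sum of $g$ over its child edges in $A_i$. Summing these totals up $S_i$ initializes the new values $g(\tau)$.

Consider removing $T_i$. Let $O_a$ be the sum of the offsets above $a$ in $S_i$. For each nonroot node $a$ of $A_i$, add $O_a-O_{\mathrm{parent}(a)}$ to the offset of its restored parent edge. This preserves $y$ up to a constant. When $T_0$ is removed, add its offsets to the base vector.

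In both operations, only edges of $A_i$ and $S_i$ enter or leave the list. ∎

### 3.3 The algorithm

Suppose that $T_d$ has just been built, so that $u^{(d)}=\bar u$. We say the algorithm is *stalled* if
$$\sum_{\tau\text{ violated}}|g(\tau)|\le m\mu .$$

A *move* on a violated edge $\tau$ shifts $V_\tau$ by $-\mathrm{sign}(g(\tau))\,\rho\mu/\mathrm{cap}(\tau)$ and draws one sample from $\tau$.

A *step* goes through the violated edges in any order. On each edge it makes moves until the total absolute shift on that edge is at least $\rho\delta$. It stops early as soon as $q$ moves have been made in total. It then refreshes all sampled arcs. Thus $g$ does not change until all moves of the step are done.

The procedure $\mathrm{Run}(i)$ is as follows.

1. Build $T_i$.
2. If $i=d$ and the algorithm is stalled, the result is STALL. If $i=d$ and it is not stalled, make one step, and the result is PROGRESS.
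3. If $i<d$, call $\mathrm{Run}(i+1)$ repeatedly. Stop with result PROGRESS once $k$ calls have returned PROGRESS. Stop with result STALL once $K$ consecutive calls have returned STALL.
4. Remove $T_i$ and return the result.

The main loop calls $\mathrm{Run}(0)$ until $K$ consecutive calls return STALL.

We abort if the time bound proved below is exceeded. Hence there are at most $\Lambda2^{O(L)}$ refreshes and calls to Facts A and B. Each call uses fresh randomness, so with high probability all calls succeed.

### 3.4 Running time

**Lemma 9.** With high probability, the following hold throughout.

(a) Every arc satisfies $|z_e-\bar z_e|\le\kappa\bar h_e/(8p)$, also during steps.

(b) Every step decreases $\Phi$ by at least $q\rho\kappa\mu/4$.

(c) Between steps, $y\in[-2,3]^V$.

*Proof.* (a) Define the *travel* of $e$ as the total absolute shift, since its last refresh, of moves on edges separating $e$. The travel bounds $|z_e-\bar z_e|$.

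Fix one refresh of $e$. A later move on a separating edge $\tau$ increases $\mathrm{travel}/(\rho\bar h_e)$ by $a=\mu/(\bar h_e\,\mathrm{cap}(\tau))$. By (2) and Lemma 7, this move samples $e$ with conditional probability at least $a$. Since $(1-a)e^a\le1$, the process
$$\mathbf 1[e\text{ not yet sampled}]\cdot\exp\big(\mathrm{travel}/(\rho\bar h_e)\big)$$
is a nonnegative supermartingale starting at $1$. It reaches $e^\Lambda$ with probability at most $e^{-\Lambda}$. By a union bound over refreshes, with high probability every arc has travel at most $\Lambda\rho\bar h_e$ between steps.

Within one step, an edge $\tau$ separating $e$ is shifted by at most $\rho\delta+\rho\mu/\mathrm{cap}(\tau)$. By (5) and (2), this is at most $2\rho\bar h_e$. At most $2H$ edges separate $e$. So the travel never exceeds $(\Lambda+4H)\rho\bar h_e\le\kappa\bar h_e/(8p)$.

(b) Let $\eta_\tau$ be the total absolute shift on $\tau$ in the step, and let $\Delta_e$ be the change in $z_e$. By (a), Lemma 5(b) and (5), the change in $\Phi$ is at most
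$$\sum_e\bar x_e\Delta_e+\frac\kappa2\sum_e\bar u_e|\Delta_e|\ \le\ -\sum_\tau\eta_\tau|g(\tau)|+\frac\kappa2\sum_\tau\eta_\tau\mathrm{cap}(\tau)\ \le\ -\frac12\sum_\tau\eta_\tau|g(\tau)| .$$
If $q$ moves were made, the decrease is at least $q\rho\kappa\mu/2$.

Otherwise $q\ge2$, because a step makes at least one move. Hence $q\le2\delta m$. Every violated edge has $\eta_\tau\ge\rho\delta$, and the algorithm was not stalled. So the decrease is at least $\rho\delta m\mu/2\ge q\rho\mu/4$.

(c) We use induction on steps. By the induction hypothesis, each guard arc $(v,s)$ has $\bar h_e\le5$. Its travel is therefore less than $1$, so $y\in[-3,4]^V$ after the step. Now (3), (4) and (b) give $F_\sigma(y)\le c^*$. Hence $z_e\le1$ on all guard arcs, which implies $-2\le y_v\le3$. ∎

A call to $\mathrm{Run}(i)$ with $i<d$ makes at most $kK$ direct subcalls. So $\mathrm{Run}(i)$ contains at most $q(kK)^{d-i}$ moves, and at most that many refreshes. In particular,
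$$\text{one call to }\mathrm{Run}(0)\text{ contains at most }m(2K)^d\le m/\rho\text{ moves.}\tag{6}$$
One call to $\mathrm{Run}(0)$ builds $T_i$ at most $(kK)^i$ times, each time with $N_i\le q(kK)^{d-i+1}$. By Lemma 8, it costs
$$\big(m+q(kK)^{d+1}\big)L^{O(1)}=mkL^{O(d)}.$$

If it returns PROGRESS, it contains at least $k^d$ steps, so it decreases $\Phi$ by at least $m\mu\rho\kappa/4$. By (3) and (4), this happens $O(L/(\rho\kappa))$ times. The main loop therefore makes $O(KL/(\rho\kappa))=L^{O(d)}$ calls. Its total time is $mkL^{O(d)}\le m\,\mathcal X(R)$.

### 3.5 Recovering a flow from the stalls

Label the last $K$ calls to $\mathrm{Run}(0)$ by $\alpha_0=1,\dots,K$, in chronological order. Inside each labelled call to $\mathrm{Run}(i)$ with $i<d$, label the last $K$ subcalls by $\alpha_{i+1}=1,\dots,K$. All labelled calls return STALL. So each $\alpha\in\{1,\dots,K\}^{d+1}$ names a moment at which the algorithm was stalled.

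Let $y^\alpha,x^\alpha,u^\alpha,u^{\alpha,i}$ be the values of $y,\bar x,\bar u,u^{(i)}$ at that moment. Thus $u^{\alpha,d}=u^\alpha$. Put
$$\hat u^\alpha=2^{-d-4}\sum_{i=0}^du^{\alpha,i}.$$
We replay the computation with the same random choices and pause at these $K^{d+1}$ moments. We spend $mL^{O(1)}$ time at each, which is within the time bound.

**One vector per stall.** At moment $\alpha$, the unique routing of $g$ in $T_d$ sends $|g(\tau)|$ across each edge $\tau$. Decompose it into paths, each of which has at most $2H$ edges. Discard the paths that use a violated edge. Since the algorithm is stalled, the discarded paths carry at most $m\mu$ in total. The remaining paths route, with congestion $\kappa$, a demand $g'$ on $\bar V$ with $\|g-g'\|_1\le2m\mu$.

By Lemma 6 and Fact B, we can compute a routing $r^\alpha$ of $g'$ in $\bar G$ with
$$|r_e^\alpha|\le2\kappa Q^{d+1}\sum_iu_e^{\alpha,i}=\hat u_e^\alpha .$$
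Set $r^\alpha=0$ on loops, and let $f^\alpha=x^\alpha-r^\alpha$. Then
$$\sum_{v\ne s,t}|\mathrm{ex}_{f^\alpha}(v)|\le2m\mu.\tag{7}$$

**Averaging.** The vector $f^\alpha$ may violate the bounds $0\le f\le c$. To fix this, put
$$\omega(j)=\frac{2^{j-1}}{2^K-1},\qquad\omega_\alpha=\prod_{i=0}^d\omega(\alpha_i),\qquad\tilde f=\sum_\alpha\omega_\alpha f^\alpha,\qquad\tilde u=\sum_\alpha\omega_\alpha u^\alpha .$$
The weights $\omega_\alpha$ sum to $1$.

**Lemma 10.** Entrywise, $\sum_\alpha\omega_\alpha\hat u^\alpha\le\tilde u/2$. Consequently $\tilde u/2\le\tilde f\le c$.

*Proof.* Fix $i$. The vector $u^{\alpha,i}$ depends only on the prefix $(\alpha_0,\dots,\alpha_i)$. This prefix has total weight $\omega(\alpha_0)\cdots\omega(\alpha_i)$.

Suppose that $\alpha_i\ge2$, and let
$$\alpha'=(\alpha_0,\dots,\alpha_{i-1},\ \alpha_i-1,\ K,\dots,K).$$
No step occurs between the stall $\alpha'$ and the start of the call labelled $(\alpha_0,\dots,\alpha_i)$. Hence $u^{\alpha,i}=u^{\alpha'}$.

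Since $\omega(j)=2\omega(j-1)$ and $\omega(K)\ge1/2$, the weight of the prefix is at most $2^{d-i+1}\omega_{\alpha'}$. Distinct prefixes give distinct $\alpha'$. So these prefixes contribute at most $2^{d-i+1}\tilde u$ to $\sum_\alpha\omega_\alpha u^{\alpha,i}$.

The prefixes with $\alpha_i=1$ have total weight $\omega(1)\le2^{1-K}$. By the choice of $K$, we have $u^{\alpha,i}\le2^{K-1}\tilde u$, so they contribute at most $\tilde u$.

The first claim now follows from $\sum_{i=0}^d(2^{d-i+1}+1)\le2^{d+3}$. For the second, average the inequalities $u^\alpha-\hat u^\alpha\le f^\alpha\le c-u^\alpha+\hat u^\alpha$. ∎

**Lemma 11.** $\mathrm{val}_{\sigma-5\delta}(\tilde f)\ge\min_\alpha F_\sigma(y^\alpha)-13m\mu$.

*Proof.* Fix $\alpha$, and let $z$ be the vector $(z_e)$ at that moment. We first show that, for each $i$,
$$\sum_e|z_e|\,u_e^{\alpha,i}\le3m\mu+\delta\|u^{\alpha,i}\|_1.\tag{8}$$
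Let $z'$ be the vector $(z_e)$ at the time the relevant $T_i$ was built. By Lemmas 9(a) and 5(b), $u^{\alpha,i}_e\le2u_e(z'_e)$. Lemma 5(a) then gives $|z'_e|u_e^{\alpha,i}\le2\mu+\delta u_e^{\alpha,i}$.

This $T_i$ has remained on the stack since it was built. So by (5), each later move changes $z$ by a vector $\Delta$ with $\sum_eu_e^{\alpha,i}|\Delta_e|\le\rho\mu$. By (6), $\sum_eu_e^{\alpha,i}|z_e-z'_e|\le m\mu$. This proves (8).

Next, $c_ez_e^+-z_ex_e(z_e)=|z_e|u_e(z_e)$. With Lemmas 9(a) and 5(b), this gives
$$c_ez_e^+-z_ef_e^\alpha\le|z_e|\,(2u_e^\alpha+\hat u_e^\alpha).$$
Sum over $e$ and apply (8), using $3(d+1)2^{-d-4}\le1$:
$$F_\sigma(y^\alpha)-\sum_ez_ef_e^\alpha\le7m\mu+2\delta\|u^\alpha\|_1+\delta\|\hat u^\alpha\|_1 .$$
By (1), (7) and Lemma 9(c), we have $\sum_ez_ef^\alpha_e\le\mathrm{val}_\sigma(f^\alpha)+6m\mu$. Averaging over $\alpha$ and using Lemma 10 yields
$$\min_\alpha F_\sigma(y^\alpha)\le\mathrm{val}_\sigma(\tilde f)+13m\mu+\tfrac52\delta\|\tilde u\|_1\le\mathrm{val}_\sigma(\tilde f)+13m\mu+5\delta\|\tilde f\|_1 .$$
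Since $\tilde f\ge0$, this is the claim. ∎

**Restoring conservation.** By (7), the total imbalance of $\tilde f$ at nonterminals is at most $2m\mu$. Cancel cycles using Fact C, and then make two passes.

1. In topological order, reduce the outflow of each nonterminal whose outflow exceeds its inflow, until they are equal. This only passes deficits forward, so it lowers $\nu$ by at most $2m\mu$.
2. In reverse order, reduce the inflow of each nonterminal whose inflow exceeds its outflow, until they are equal. This does not lower $\nu$.

The result is acyclic and conserved at nonterminals. If it has $\nu<0$, replace it by $0$. We obtain a flow $f\le\tilde f$ with $\nu(f)\ge\nu(\tilde f)-2m\mu$.

All lengths $\ell_e+\sigma-5\delta$ are nonnegative, so
$$\mathrm{val}_{\sigma-5\delta}(f)\ge\min_\alpha F_\sigma(y^\alpha)-15m\mu .$$
Return $f$ and the best $y^\alpha$, clipped to $[0,1]^V$. Since $15m\mu=\xi$, Proposition 4 follows. ∎

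## 4. Proof of Theorem 3

**Trimming.** Call an $s$–$t$ path *short* if its length under $\ell+\gamma$ is at most $1$. If there is no short path, return $f=0$ and $y_v=\min\{1,\mathrm{dist}_{\ell+\gamma}(s,v)\}$, which has $F_\gamma(y)=0$.

Otherwise, find the largest bottleneck capacity of a short path, by binary search over the capacities and Dijkstra's algorithm. Scale the capacities so that it equals $1$. Define $y^\circ$ by the same distance formula, using only arcs of capacity greater than $1$. Then $y^\circ$ is a potential and $F_\gamma(y^\circ)\le m$.

Delete all arcs with $\ell_e>1$ or $c_e<\gamma^2/(9m)$, and cap the remaining capacities at $3m/\gamma$. Write $F'$ and $P'$ for the quantities in this trimmed network. A short path of capacity $1$ survives, so
$$F'_\sigma(y)\ge P'_\sigma\ge\gamma/3\qquad\text{for all potentials }y\text{ and all }\sigma\le2\gamma/3.\tag{9}$$

**Phases.** Let $J=\lceil CL\rceil$ for a large constant $C$, and put
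$$\delta=\frac{\gamma}{3(J+5)},\qquad\sigma_j=\frac\gamma3+(j+5)\delta,\qquad\xi_j=2^{-j}\,\frac{3m^2}{\gamma}.$$
Then $\sigma_J=2\gamma/3$ and $\xi_J\le\delta\gamma/6$.

Start with $y^0=\mathbf 1_{\{t\}}$. In phase $j=1,2,\dots$, apply Proposition 4 with $\sigma_j$, $\xi_j$ and starting potential $y^{j-1}$. Call the output $(f^j,y^j)$. Stop as soon as $\delta\|f^j\|_1\ge\xi_j$.

The hypothesis of Proposition 4 holds in phase $1$, because $F'_0(y^0)\le2\xi_1$. If phase $j$ does not stop, then
$$P'_{\sigma_{j+1}}\ge\mathrm{val}_{\sigma_j-5\delta}(f^j)-6\delta\|f^j\|_1\ge F'_{\sigma_j}(y^j)-7\xi_j .$$
This is the hypothesis for phase $j+1$.

If phase $J$ is reached, (9) gives $\|f^J\|_1\ge\nu(f^J)\ge\gamma/3-\xi_J\ge\gamma/6$. So we stop by phase $J$.

**Output.** Let $(f,y)$ be the pair at which we stop, in phase $j$. Since $\sigma_j-5\delta\ge\gamma/3+\delta$,
$$\mathrm{val}_{\gamma/3}(f)\ge\mathrm{val}_{\sigma_j-5\delta}(f)+\xi_j\ge F'_{2\gamma/3}(y)\ge\gamma/3 .$$
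In particular $\|f\|_1\ge\gamma/3$, so
$$\mathrm{val}_0(f)\ge F'_{2\gamma/3}(y)+\gamma^2/9 .$$

If $\mathrm{val}_0(f)\ge m$, return $(f,y^\circ)$. Otherwise return $(f,y)$, with $y=0$ on any discarded vertices. In this case $F'_{2\gamma/3}(y)<m$, and the arcs changed by trimming contribute to $F_\gamma(y)$ as follows.

* A capped arc has $\nabla_ey-\ell_e-2\gamma/3<\gamma/3$, so it contributes $0$.
* An arc with $\ell_e>1$ contributes $0$.
* The deleted arcs of small capacity contribute at most $\gamma^2/9$ in total.

Hence $F_\gamma(y)\le\mathrm{val}_0(f)$.

There are $O(L)$ phases and $1/\delta=O(L/\gamma)$, which gives the time bound. The output can be checked in linear time, and we restart on failure. ∎

## 5. Linear weights

From now on the network is acyclic. We delete arcs that lie on no $s$–$t$ path.

**Proposition 12.** For linear weights $w_e\in[w_{\min},w_{\max}]$, a $(1-\epsilon)$-approximate maximum-weight flow can be found with $O(\log(2DW/\epsilon))$ calls to Theorem 3. Each call has at most $2m$ arcs, uses $\gamma=\epsilon/(16D)$, and needs $O(m)$ additional time.

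*Proof.* Let $\mathrm{lev}_v$ be the number of arcs on a longest path from $s$ to $v$. Then $\nabla_e\mathrm{lev}\ge1$, and $\sum_ex_e\nabla_e\mathrm{lev}=D\nu(x)$ for every flow $x$.

We maintain a flow $x$ and prices $\pi\in\mathbb R^V$ with $\pi_s=0$ and $\pi_t=\lambda>0$. Put $a_e=w_e-\nabla_e\pi$, so that $a\cdot x=w\cdot x-\lambda\nu(x)$. Define the gap
$$\Gamma(x,\pi)=\sum_e(c_ea_e^+-a_ex_e)=\sum_e\big((c_e-x_e)a_e^++x_ea_e^-\big).$$
An optimal flow $x^*$ satisfies $a\cdot x^*\le\sum_e c_ea_e^+$ and $\nu(x^*)\le\mathrm{OPT}/w_{\min}$. Therefore
$$\mathrm{OPT}\le w\cdot x+\Gamma(x,\pi)+\lambda\,\mathrm{OPT}/w_{\min}.\tag{10}$$
Start with $x=0$ and $\pi=w_{\max}\,\mathrm{lev}$. Then $\Gamma=0$ and $\lambda=Dw_{\max}$.

**One round.** Put $\theta=\lambda/2$. For each arc $e$, create a forward copy with capacity $c_e-x_e$ and length $a_e^-/\theta$, and a backward copy with capacity $x_e$ and length $a_e^+/\theta$. Theorem 3 gives a pair $(f,y)$ in this residual network. Let $x'$ be $x$ augmented by $f$, and let
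$$\pi'=\pi-\theta y+\gamma\theta\,\mathrm{lev}.$$
Then $x'$ is a flow with $\nu(x')=\nu(x)+\nu(f)$, and $\lambda'=\theta(1+\gamma D)\le\frac34\lambda$.

We have $a'_e=a_e+\theta\nabla_ey-\gamma\theta\nabla_e\mathrm{lev}$. Since $\nabla_e\mathrm{lev}\ge1$,
$$
\begin{aligned}
(a'_e)^+&\le a_e^++\theta\,(\nabla_ey-a_e^-/\theta-\gamma)^+,\\
(a'_e)^-&\le a_e^-+\theta\,(-\nabla_ey-a_e^+/\theta-\gamma)^++2\gamma\theta\,\nabla_e\mathrm{lev}.
\end{aligned}
$$
Multiply these by $c_e-x_e$ and $x_e$ respectively, and sum:
$$\Gamma(x,\pi')\le\Gamma(x,\pi)+\theta F_\gamma(y)+2\gamma\theta D\nu(x).$$
By the choice of residual lengths $\ell$, we have $a\cdot(x'-x)\ge-\theta\,\ell\cdot f$. Hence
$$a'\cdot(x'-x)\ge\theta\,\mathrm{val}_0(f)-\gamma\theta D\nu(f),\qquad w\cdot(x'-x)\ge\theta\,\mathrm{val}_0(f)+\theta\nu(f).$$
Now use $\Gamma(x',\pi')=\Gamma(x,\pi')-a'\cdot(x'-x)$ and $0\le F_\gamma(y)\le\mathrm{val}_0(f)$. We obtain
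$$\Gamma(x',\pi')\le\Gamma(x,\pi)+\gamma D\lambda\,\nu(x'),\qquad\lambda\,\nu(f)\le2\,w\cdot(x'-x).\tag{11}$$

**All rounds.** Repeat until $\lambda\le\epsilon w_{\min}/2$, which takes $O(\log(2DW/\epsilon))$ rounds. Let $\lambda_j$ and $f^j$ be the values in round $j$. By (11), the final gap is at most
$$\gamma D\sum_j\lambda_j\sum_{i\le j}\nu(f^i)\le4\gamma D\sum_i\lambda_i\nu(f^i)\le8\gamma D\cdot\mathrm{OPT}=\frac\epsilon2\,\mathrm{OPT}.$$
The claim follows from (10). ∎

## 6. Concave weights: proof of Theorem 1

Subtracting the nonnegative constants $\psi_e(0)$ only strengthens the required guarantee, so assume $\psi_e(0)=0$. Write $\Psi(x)=\sum_e\psi_e(x_e)$, and define $\hat\Psi$ and $\tilde\Psi$ likewise from the functions below.

**Bounding the slopes.** Let $P_e$ be an $s$–$t$ path through $e$ with the largest bottleneck capacity, and call that capacity $\chi_e$. Every flow decomposes into at most $m$ paths, so it puts at most $m\chi_e$ on $e$. We may therefore assume $c_e\le m\chi_e$.

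The flow $x^0=\frac1m\sum_e\chi_e\mathbf 1_{P_e}$ satisfies $x^0_e\ge\chi_e/m$. It can be computed in $O(m)$ time from widest-path trees out of $s$ and into $t$. Define, for $z\in[0,c_e]$,
$$\hat\psi_e(z)=\psi_e\big(\epsilon x_e^0+(1-\epsilon)z\big)-\psi_e(\epsilon x^0_e).$$
Then $\hat\Psi\le\mathrm{OPT}$ on flows. By concavity,
$$0<\hat\psi_e'\le\frac{\psi_e(\epsilon x_e^0)}{\epsilon x^0_e}\le\frac{m\,\mathrm{OPT}}{\epsilon\chi_e}.$$
Put $\eta_e=\epsilon^2\chi_e/m^2$. Then $\eta_e\max\hat\psi'_e\le\epsilon\,\mathrm{OPT}/m$.

**Linearizing around a flow $x$.** Cut $[0,c_e]$ at $x_e$ and at those points $x_e\pm2^j\eta_e$ and $2^j\eta_e$, for integers $j\ge0$, that lie in the interval. This gives $O(L)$ pieces.

Let $\tilde\psi_e$ be the piecewise-linear function with $\tilde\psi_e(0)=0$ whose slope on each piece is the value of $\hat\psi'_e$ at the endpoint farther from $x_e$. It is concave. We claim that for all $z\in[0,c_e]$,
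$$\tilde\psi_e(z)-\tilde\psi_e(x_e)\le\hat\psi_e(z)-\hat\psi_e(x_e),\tag{12}$$
$$\tilde\psi_e\Big(\frac{x_e+z}2\Big)-\tilde\psi_e(x_e)\ge\frac{\hat\psi_e(z)-\hat\psi_e(x_e)}2-\frac{\epsilon\,\mathrm{OPT}}m,\tag{13}$$
$$\tilde\psi_e(z)\le2\hat\psi_e(z)+\frac{\epsilon\,\mathrm{OPT}}m.\tag{14}$$

Inequality (12) holds because $\tilde\psi_e'\le\hat\psi_e'$ to the right of $x_e$, and $\tilde\psi_e'\ge\hat\psi_e'$ to the left.

For (13), let $\eta_e<r<|z-x_e|/2$. A piece containing a point at distance $r$ from $x_e$ lies within distance $2r$ of $x_e$. So $\tilde\psi_e'(x_e+r)\ge\hat\psi_e'(x_e+2r)$ if $z>x_e$, and $\tilde\psi_e'(x_e-r)\le\hat\psi_e'(x_e-2r)$ if $z<x_e$. Integrate over $r$. The range $r\le\eta_e$ contributes an error of at most $\epsilon\,\mathrm{OPT}/m$.

For (14), the piece containing a point $r>\eta_e$ lies to the right of $r/2$. So $\tilde\psi'_e(r)\le\hat\psi'_e(r/2)$, and we integrate again.

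**Iterating.** Replace each arc by parallel arcs, one per piece, with the piece's length as capacity and its slope as weight. The new network has $O(mL)$ arcs, depth $D$, and weight ratio at most $W$. By concavity its optimum is $\max\tilde\Psi$, which is at most $3\,\mathrm{OPT}$ by (14).

Apply Proposition 12 and add up the parallel arcs. This gives a flow $x'$ with $\tilde\Psi(x')\ge\max\tilde\Psi-3\epsilon\,\mathrm{OPT}$.

Let $\hat x$ maximize $\hat\Psi$. Comparing $x'$ with the flow $(x+\hat x)/2$, and using (12) and (13), we get
$$\hat\Psi(\hat x)-\hat\Psi(x')\le\tfrac12\big(\hat\Psi(\hat x)-\hat\Psi(x)\big)+4\epsilon\,\mathrm{OPT}.$$
Start from $x=0$ and repeat $\lceil\log_2(1/\epsilon)\rceil$ times. The final $x$ satisfies $\hat\Psi(x)\ge\hat\Psi(\hat x)-9\epsilon\,\mathrm{OPT}$.

Output the flow $\epsilon x^0+(1-\epsilon)x$. If $x^*$ maximizes $\Psi$, the output has value at least
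$$\Psi\big(\epsilon x^0+(1-\epsilon)x^*\big)-9\epsilon\,\mathrm{OPT}\ge(1-10\epsilon)\,\mathrm{OPT}.$$
Finally, replace $\epsilon$ by $\epsilon/10$.

We made $O(L\log(2DW/\epsilon))=O(L^2\log(2W))$ calls to Theorem 3. Each has $O(mL)$ arcs and $1/\gamma=O(D/\epsilon)$. The total expected time is therefore $m\log(2W)\,\mathcal X(\min\{m,D/\epsilon\})$. ∎

## 7. Proof of Corollary 2

**Minimum-cost flow.** Let capacities, costs and required net inflows $b_v$ be integers of absolute value at most $U$, with $\sum_vb_v=0$. Put $M=2mU^2$. Build the standard transportation network of depth $3$, with a node for each original arc and each original vertex:

* For each arc $e$, add $s\to e$ and $e\to\mathrm{tail}(e)$ with weight $M$, and $e\to\mathrm{head}(e)$ with weight $M-\mathrm{cost}_e$. All three have capacity $c_e$.
* For each vertex $v$, add $v\to t$ with weight $M$ and capacity $b_v+\sum_{e:\,\mathrm{tail}(e)=v}c_e$. If this number is negative, the instance is infeasible.

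For a flow $x$, let $f_e$ be its value on $e\to\mathrm{head}(e)$. Flows of value $\sum_ec_e$ correspond exactly to feasible solutions $f$ of the original instance.

The weight of $x$ is $3M\nu(x)-\mathrm{cost}\cdot f$, and $|\mathrm{cost}\cdot f|\le M/2$. So an integral maximum-weight flow gives a minimum-cost solution whenever one exists.

Here $W\le3$ and $\mathrm{OPT}\le7m^2U^3$. Theorem 1 with $\epsilon=1/(8m^2U^3)$ has additive error less than $1$. Add a return arc from $t$ to $s$ and round by Fact C. The result is an integral optimum. For $U=m^{O(1)}$ we have $L=O(\log m)$, which gives the stated time.

**Bipartite $b$-matching.** Use the usual network of depth $3$. Give the arcs at $s$ and $t$ weight $w_{\min}/3$, and subtract $2w_{\min}/3$ from each middle arc. All path weights are unchanged, and the weight ratio is at most $3W$. Apply Theorem 1 and round by Fact C. ∎

## References

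* [BCK+24] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg, S. Sachdeva. Almost-linear time algorithms for decremental graphs: min-cost flow and more via duality. FOCS 2024. arXiv:2407.10830.
* [BLL+21] J. van den Brand, Y. T. Lee, Y. P. Liu, T. Saranurak, A. Sidford, Z. Song, D. Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. STOC 2021.
* [CGH+20] L. Chen, G. Goranci, M. Henzinger, R. Peng, T. Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. FOCS 2020. arXiv:2005.02368.
* [CKL+22] L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022; J. ACM 72(3), 2025.
* [DP14] R. Duan, S. Pettie. Linear-time approximation for maximum weight matching. J. ACM 61(1), 2014.
* [Gor19] G. Goranci. Dynamic graph algorithms and graph sparsification: new techniques and connections. PhD thesis, 2019. arXiv:1909.06413.
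* [HS90] D. S. Hochbaum, J. G. Shanthikumar. Convex separable optimization is not much harder than linear optimization. J. ACM 37(4), 1990.
* [KMPS26] R. Kyng, S. Meierhans, M. Probst Gutenberg, A. Sulser. A simpler and faster min-cost flow solver via min-ratio cycles from distance oracles. arXiv:2609.23852.
* [KP15] D. Kang, J. Payor. Flow rounding. arXiv:1507.08139.
* [Li26] J. Li. Balancing weights, directed sparsification, and augmenting paths. arXiv:2604.14633.
* [LW26] J. Li, A. Wice. Maximum flow without the outer IPM. arXiv:2608.17384.
* [MPRV17] T. Mai, R. Peng, A. B. Rao, V. V. Vazirani. Concave flow on small depth directed networks. arXiv:1704.07791.
* [Pen16] R. Peng. Approximate undirected maximum flows in $O(m\,\mathrm{polylog}(n))$ time. SODA 2016. arXiv:1411.7631.
* [RST14] H. Räcke, C. Shah, H. Täubig. Computing cut-based hierarchical decompositions in almost linear time. SODA 2014.
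* [She13] J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
* [ST83] D. D. Sleator, R. E. Tarjan. A data structure for dynamic trees. J. Comput. Syst. Sci. 26(3), 1983.
* [ZH23] D. W. Zheng, M. Henzinger. Multiplicative auction algorithm for approximate maximum weight bipartite matching. IPCO 2023.
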